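\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\bdy}{\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Heegaard distance is unbounded in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
S~Schleimer [Geom.\ Topol.\ 2004] proved that the Heegaard splittings of a
fixed closed 3--manifold have bounded distance. We show that no such bound
need hold over its finite covers. We construct a closed hyperbolic
3--manifold having covers, of degrees $D\to\infty$, with splittings of genus
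$O(\log^2 D)$ and of distance at least a constant times $D/\log^4 D$. Thus
these covers have very small Heegaard genus, while all of their
incompressible surfaces have genus nearly linear in the degree. The covers
are obtained by gluing four long surface bundles together along two annuli.
The distance is estimated by a sweepout argument.
\end{abstract}

\maketitle

\section{Introduction}

The {\em distance} of a Heegaard splitting, defined by
J~Hempel~\cite{Hempel}, records how far apart the meridians of the two
handlebodies lie in the curve complex. A splitting of distance $d$ controls
the other surfaces in its manifold:
\begin{itemize}
\item every closed orientable incompressible surface has genus at least
$d/2$, by K~Hartshorn~\cite{Hartshorn}, and
\item every Heegaard surface of genus less than $d/2$ is isotopic to the
given one or to a stabilization of it, by M~Scharlemann and
M~Tomova~\cite{ST}.
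\end{itemize}

Hempel found splittings of arbitrarily large distance by varying the gluing
map, and with it the manifold. The manifold must vary, since
S~Schleimer~\cite{Schleimer} has shown that distance is bounded in any one
closed 3--manifold. As far as we know, it has been open whether distance is
also bounded over all finite covers of one manifold.

The usual sources of splittings in covers are of no help. Lifting a
splitting cannot increase its distance. The familiar covers of small genus
are the cyclic covers of a surface bundle, and there the fiber bounds the
distance. Moreover, small genus tends to force a fibration. This is the
theme of work of M~Lackenby~\cite{Lackenby} on regular covers, of
J~Maher~\cite{Maher} on covers of bounded genus, and of I~Biringer and
J~Souto~\cite{BS} on manifolds of bounded rank. Lackenby's {\em strong
Heegaard gradient conjecture}~\cite{Lackenby} predicts that, in the covers
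of a closed hyperbolic 3--manifold, even distance two forces the genus to
grow linearly with the degree.

We prove that distance is unbounded, and that it can grow almost linearly.

\begin{theorem}
\label{Thm:Main}
There are a closed orientable hyperbolic 3--manifold $M$, a constant $C$,
and connected covers $M_r\to M$ of finite degrees $D_r\to\infty$ with the
following property. Each $M_r$ has a Heegaard splitting whose genus $g_r$
and distance $d_r$ satisfy
$$g_r\le C\log^2 D_r \qquad\text{and}\qquad
d_r\ge \frac{D_r}{C\log^4 D_r}.$$
\end{theorem}

The two results quoted at the outset now give:

\begin{corollary}
For large $r$ the cover $M_r$ has Heegaard genus $g_r$ and a unique Heegaard
surface of that genus. All other unstabilized Heegaard surfaces in $M_r$,
and all closed orientable incompressible surfaces, have genus at least
$D_r/(2C\log^4D_r)$.
\end{corollary}

As a by-product, $M$ has strong Heegaard gradient zero. The manifold $M$ is
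built for the purpose. We do not know whether Theorem~\ref{Thm:Main} holds
for every closed hyperbolic 3--manifold.

Section~\ref{Sec:Width} shows that a splitting has large distance if its
handlebodies are far apart compared with its genus. We use sweepouts by
simplicial surfaces, as in R~Canary~\cite{Canary} and D~Bachman, D~Cooper
and M~White~\cite{BCW}. The idea of trapping a surface of bounded area in a
long product region appears in J~Hass, A~Thompson and
W~Thurston~\cite{HTT}.

In Section~\ref{Sec:Base} we obtain $M$ as a branched cover of a surface
bundle $B$. Section~\ref{Sec:Covers} constructs two long fibered covers of
$B$ with small fibers. The permutations defining them use two standard
devices from the theory of computation: counting modulo many
primes~\cite{SM}, and following a computation by its reverse~\cite{Bennett}.
In Section~\ref{Sec:Gluing} we glue three copies of the first cover to one
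copy of the second. The result is a long product with two ends attached, and
Section~\ref{Sec:Ends} shows that these ends yield handlebodies. The
estimates are collected in Section~\ref{Sec:Proof}.

\section{Width and distance}
\label{Sec:Width}

In this section $M$ is any closed orientable hyperbolic 3--manifold.

\subsection{Terminology}

We write a Heegaard splitting as $M=V\cup R\cup W$. Here $V$ and $W$ are
disjoint handlebodies of genus $g$, and $R\cong S\times[0,1]$ lies between
them. A {\em meridian} of $V$ or $W$ is an essential simple closed curve of
$S$ bounding a disk on that side.

\begin{define}
The {\em distance} of the splitting is the least $d$ for which there are
essential simple closed curves $\gamma_0,\dots,\gamma_d$ in $S$, each
disjoint from the next, running from a meridian of $V$ to a meridian of $W$.
The {\em width} is the hyperbolic distance from $V$ to $W$.
\end{define}

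\begin{theorem}
\label{Thm:Width}
Suppose that $0<\epsilon\le1$ and that $M$ has injectivity radius at least
$\epsilon$. Then a splitting of genus $g$ and distance $d$ has width at most
$21g(d+1)/\epsilon$.
\end{theorem}

\subsection{Straight surfaces}

Triangulate $S$ with at most three vertices, allowing loops and multiple
edges. Use the hyperboloid model of $\HH^3$. To each vertex of the universal
cover of $S$ assign a future timelike vector, equivariantly for
$\pi_1(S)\to\pi_1(M)$. Extend affinely over the triangles and project
radially to $\HH^3$. We call the resulting map $S\to M$ a {\em straight
surface}. It is homotopic to the inclusion. It has at most $4g+2$ triangles,
so its area is less than $16g$.

A straight surface {\em realizes} an essential simple closed curve if the
curve is isotopic to an edge whose image is a point or a closed geodesic.

\begin{lemma}
\label{Lem:Sweep}
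There are a set $\mathcal{G}$ of at most $d$ closed geodesics and a homotopy
$\phi_s\colon S\to M$, $s\in[0,1]$, through straight surfaces, such that:
\begin{enumerate}
\item $[0,1]$ is a finite union of intervals on each of which the
triangulation is fixed and the vertex vectors vary continuously;
\item each $\phi_s$ realizes some curve, either as a point or as a member of
$\mathcal{G}$; and
\item $\phi_0$ and $\phi_1$ extend over $V$ and $W$ by maps factoring
through graphs, and the resulting map $V\cup R\cup W\to M$ has degree one.
\end{enumerate}
\end{lemma}

\begin{proof}
Take curves $\gamma_0,\dots,\gamma_d$ as in the definition of distance. By
adding a curve at each end if necessary, arrange that the list begins and
ends with nonseparating meridians. Let $\mathcal{G}$ consist of the geodesic
representatives of those curves in the list which are nontrivial in $M$.

Write $S$ as a polygon with boundary word $\prod[a_i,b_i]$, where the $b_i$
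are meridians of $V$ and $b_1$ is the first curve of the list. Triangulate
by the diagonals from the initial corner, and let $\phi_0$ be a straight
surface for this triangulation. In $\pi_1(V)$ the three corners of any
triangle are labelled by elements of $\{1,a_i\}$, for a single $i$. So
$\phi_0$ factors through a rose, with every $b_i$ sent to the vertex. The
map to the rose therefore extends over $V$.

Three kinds of move are available. We may slide a vertex vector. We may
insert a vertex by subdividing a triangle, or erase such a vertex. We may
also flip an edge. To do so, insert a vertex at the center of the
surrounding quadrilateral, slide its vector from the midpoint of one
diagonal to the midpoint of the other, and erase it. Any two triangulations
with the same vertices and a common edge are related by flips that retain
this edge~\cite{Hatcher}.

Suppose that a one-vertex straight surface realizes a curve $\gamma$ of the
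list, and let $\gamma'$ be the next curve. Insert a vertex on the side of
$\gamma$ containing $\gamma'$. Flip, retaining $\gamma$, until $\gamma'$ is
an edge at the new vertex. If $\gamma'$ is trivial in $M$ then this edge
maps to a point. Otherwise slide the new vertex to the axis of $\gamma'$.
Now both curves are realized. Retaining $\gamma'$, flip until the old vertex
merely subdivides a triangle, slide it into that triangle, and erase it.

On reaching the last curve, flip to a triangulation adapted to $W$ in the
way that the first was adapted to $V$. This gives $\phi_1$. The map in (3)
induces the identity on $\pi_1(M)$, because $\pi_1(S)$ surjects. As $M$ is
aspherical, its degree is one.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Width}}

Let $w$ be the width. Choose a smooth $1$--Lipschitz function
$\rho\colon M\to\RR$ which is negative on $V$ and greater than $w-1$ on $W$.
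Fix an interval $J\subset[1,w-2]$ of length $17g/\epsilon$.

Call $c\in J$ {\em good} for $s$ if it is a regular value of $\rho\phi_s$ on
every simplex, and the curves $(\rho\phi_s)^{-1}(c)$ have images of total
length less than $\epsilon$. By the coarea formula and Sard's theorem, the
good values have positive measure for each $s$.

Given a good $c$, cut $S$ along these curves. Cap off both sides of each
curve by one singular disk lying in an embedded $\epsilon$--ball. These
balls lie in the interior of $R$. We have now written $\phi_s$ as a sum of
two cycles, $Z^-$ in $M\smallsetminus W$ and $Z^+$ in $M\smallsetminus V$.
Both sets are open handlebodies, so $Z^\pm$ bound chains $E^\pm$ in them.
The cycle $\phi_s$ also bounds the chain $E_s$ given by the map of
$V\cup(S\times[0,s])$. Define an integer $k(s,c)$ by
$$[E_s-E^--E^+]=k(s,c)\,[M].$$
It does not depend on the caps or on the choice of $E^\pm$.

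\begin{claim}
For some $s$ there are good values $c<c'$ with $k(s,c)\ne k(s,c')$.
\end{claim}

\begin{proof}
If not then $k$ depends only on $s$. A good value remains good for nearby
$s$; where the triangulation changes we choose one which is good for both
triangulations. The cycles $Z^\pm$ then move by small homotopies. Thus $k$
is locally constant, and so constant. At $s=0$ and $s=1$ the chains $E^\pm$
may be taken to factor through graphs. Hence $k(0)=0$ and, by
Lemma~\ref{Lem:Sweep}(3), $k(1)=1$. This is a contradiction.
\end{proof}

Fix such $s$, $c$ and $c'$. Capping off $(\rho\phi_s)^{-1}[c,c']$ gives a
closed surface mapped to $R$. It is nonzero in $H_2(R)$, since otherwise
$k(s,c)=k(s,c')$. So some component maps to $R\simeq S$ with nonzero degree,
and hence has genus at least $g$. Let $S'\subset S$ be the corresponding
subsurface. It has genus $g$, so its complement is a union of disks.

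Let $\gamma$ be the edge provided by Lemma~\ref{Lem:Sweep}(2). Suppose that
$\gamma$ maps to a point. Then it misses $\bdy S'$ and, being essential,
lies in $S'$. The map of nonzero degree now factors through the surface
pinched along $\gamma$. This is impossible, as each piece of the pinched
surface has genus less than $g$.

So $\gamma$ maps onto a geodesic in $\mathcal{G}$. Each arc of $\gamma$
outside $S'$ lies in a disk. Its image is therefore a geodesic arc which is
homotopic, relative to its ends, to a path shorter than $\epsilon$. Such an
arc is itself shorter than $\epsilon$. We conclude that $\rho$ sends an
entire member of $\mathcal{G}$ into the $\epsilon$--neighborhood of $J$.

It follows that $[1,w-2]$ cannot contain $d+1$ intervals of length
$17g/\epsilon$ separated by gaps of length three. As $g\ge2$ this gives
$w-3\le19g(d+1)/\epsilon$, and the theorem follows. \qed

\section{The base manifold}
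\label{Sec:Base}

\subsection{A surface bundle}

Let $H$ be the product of an interval and a one-holed surface of genus two.
This is a handlebody of genus four. On $F=\bdy H$ choose oriented simple
closed curves $\ell$ and $m$ which cross once, at a point $*$, and which are
part of a basis for $\pi_1(H,*)$. Name a basis $a,c,u,w$ of this free group
so that
$$\ell=u \qquad\text{and}\qquad m=cw.$$

\begin{lemma}
There is an orientation-preserving diffeomorphism $\psi$ of $(H,*)$ such
that $\ell$ and $\psi(m)$ fill $F$, and such that $\psi_*$ fixes $a$, $u$
and $w$ and sends $c$ to $aca^{-1}$.
\end{lemma}

\begin{proof}
Handle slides give a diffeomorphism $\psi_0$ inducing this automorphism.
There are two meridians of $H$ which fill $F$, since some pseudo-Anosov map
extends over $H$~\cite{FL}. The product of opposite Dehn twists about them
is a pseudo-Anosov map $\psi_1$~\cite{Thurston88}. It extends over $H$ and
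acts trivially on $\pi_1(H,*)$. Orbits of $\psi_1$ leave every bounded set
of the curve complex~\cite{MM}. So we may take $\psi=\psi_1^j\psi_0$ with
$j$ large.
\end{proof}

Let $B=F\times[0,1]/\bigl((p,1)\sim(\psi(p),0)\bigr)$, with fibration
$f\colon B\to\RR/\ZZ$ and a fixed Riemannian metric. We regard $\ell$ and
$m$ as lying in $F\times\{0\}$. Near $*$ fix coordinates $(x,y,z)$ in which
$\ell$ is the $x$--axis, $m$ is the $y$--axis, and $z=f$ is the product
coordinate. The group $\pi_1(B,*)$ maps onto
\begin{equation}
\label{Eqn:Group}
\bigl\langle\, a,c,u,w,t \bigm| [t,a]=[t,u]=[t,w]=1,\ \
t^{-1}ct=aca^{-1}\,\bigr\rangle,
\end{equation}
where $t$ is the loop $*\times[0,1]$.

\subsection{A link}

For $0<\delta\le1/5$ define a link in $B$ by
$$L_\delta=(\ell\times\{\delta\})\cup(m\times\{2\delta\})\cup
(\ell\times\{3\delta\})\cup(m\times\{4\delta\}).$$
Put $L=L_{1/5}$. Reparameterizing $[0,1]$ gives a homeomorphism
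$(B,L)\to(B,L_\delta)$ which is Lipschitz with constant independent of
$\delta$.

\begin{lemma}
The link $L$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $F_0=F\times\{0\}$, and let $F_1,F_2,F_3$ be fibers lying between
consecutive components of $L$. These four fibers cut the exterior of $L$
into pieces. Each piece is the exterior of an essential level curve $\gamma$
in $F\times[0,1]$. It is irreducible with incompressible boundary, so the
exterior of $L$ is irreducible and the $F_i$ are incompressible.

Each piece is a union, along two annuli, of a collar of its boundary torus
and a product over $F\smallsetminus\gamma$. The boundary subgroups of
$F\smallsetminus\gamma$ form a malnormal family in a free group. Hence every
$\ZZ^2$ subgroup of a piece is peripheral.

Let $T$ be an incompressible torus meeting the $F_i$ minimally, and suppose
that the intersection is nonempty. Then $T$ is cut into essential annuli. If
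such an annulus spans its piece, it is isotopic in $F\times[0,1]$ to a
vertical annulus. Its ends then have zero intersection number with $\gamma$.
If both ends lie on one side, the annulus cuts off a solid torus from
$F\times[0,1]$. By minimality this solid torus contains $\gamma$, so the
ends are parallel to $\gamma$.

Thus a curve of $T\cap F_i$ has zero intersection number with both
neighboring components of $L$. Since $\ell$ and $\psi(m)$ fill, $T$ misses
$F_0$. Let $F_i$ be the highest fiber met by $T$. The curves of $T\cap F_i$
are parallel to the component of $L$ just above $F_i$, so they cross the
component just below. This is a contradiction.

So the exterior of $L$ is atoroidal. It is not Seifert fibered, as it has
boundary and contains a closed incompressible surface of genus four. Now
apply Thurston's hyperbolization theorem~\cite{Thurston82}.
\end{proof}

Let $\OO$ be the orbifold with underlying space $B$ and with cone angle
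$2\pi/q$ along $L$. By hyperbolic Dehn filling~\cite{DM} we may fix an {\em
even} $q$ for which $\OO$ is hyperbolic. By Selberg's lemma $\OO$ is
finitely covered by a closed orientable hyperbolic manifold. This is the
manifold $M$ of Theorem~\ref{Thm:Main}. We take the branched covering
$M\to B$ to be Lipschitz.

From now on $C$ denotes a positive constant which may change from line to
line, but which depends only on the choices made in this section.

\section{Two covers of the bundle}
\label{Sec:Covers}

Fix $r\ge2$. Let $p_1<\dots<p_r$ be the first $r$ primes and let $P$ be
their product. The construction also involves a positive integer $n$. It
will be chosen in Lemma~\ref{Lem:Fibration}, independently of $r$.
Permutations act on the right.

\subsection{The permutations}

Let $I$ consist of $0,1,\dots,r$ together with $2p_r$ further {\em idle}
elements. For $1\le\nu\le r$ choose a permutation $\rho_\nu$ of $I$ which is
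a product of two disjoint $p_\nu$--cycles. One cycle is to contain $\nu-1$,
the other is to contain $\nu$, and all their remaining entries are to be
idle. Define the transposition
$$\kappa_{\nu,k}=\rho_\nu^{-k}\,(\nu-1\ \ \nu)\,\rho_\nu^{k}.$$
It exchanges $\nu-1$ and $\nu$ if $p_\nu$ divides $k$. Otherwise it
exchanges two idle elements. For $r<\nu\le2r$ put
$\rho_\nu=\rho_{2r+1-\nu}$ and $\kappa_{\nu,k}=\kappa_{2r+1-\nu,k}$. Then
\begin{gather}
\label{Eqn:Undo}
\kappa_{1,k}\cdots\kappa_{2r,k}=1, \\
\label{Eqn:Rare}
\kappa_{1,k}\cdots\kappa_{r,k}\ \text{ sends $0$ to $r$ if and only if $P$
divides $k$.}
\end{gather}
The first holds because the product is a palindrome of involutions of even
length. For the second, if $p_\nu$ is the first prime not dividing $k$ then
$0$ advances to $\nu-1$ and stays there.

Let $\Lambda=I\times\{1,\dots,2r\}$ and let $\lambda_*=(r,r+1)\in\Lambda$.
By Chebyshev's estimate $p_r\le C\log P$, and so
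\begin{equation}
\label{Eqn:Size}
|\Lambda|\le C\log^2P.
\end{equation}
Given signs $\sigma\colon I\to\{\pm1\}$ and
$\sigma'\colon\Lambda\to\{\pm1\}$, define permutations of
$\Omega=\Lambda\times\ZZ/2P\ZZ$ by
\begin{align*}
(i,\nu,k)\,t&=(i,\nu,k+n), &
(i,\nu,k)\,a&=(i\rho_\nu^{\,n},\nu,k),\\
(i,\nu,k)\,u&=(i,\nu,k+\sigma'(i,\nu)), &
(i,\nu,k)\,c&=(i\kappa_{\nu,k},\nu,k),
\end{align*}
$$(i,\nu,k)\,w=\begin{cases}(i,\nu+1,k)&\text{if }\nu<2r,\\
(i,1,k+\sigma(i))&\text{if }\nu=2r.\end{cases}$$
The permutation $t$ commutes with $a$, $u$ and $w$. The last relation
of~(\ref{Eqn:Group}) holds because
$\kappa_{\nu,k-n}=\rho_\nu^{\,n}\kappa_{\nu,k}\rho_\nu^{-n}$. So we obtain a
finite cover of $B$ whose fiber over $*$ is $\Omega$. We call the points of
$\Omega$ {\em vertices}.

\subsection{Strands}

An {\em $\ell$--strand} is a component of the preimage of $\ell$, and
similarly for $m$. Each vertex lies on one strand of each kind.

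There is one $\ell$--strand for each $\lambda\in\Lambda$. Along it $k$
changes by $\sigma'(\lambda)$ at every step. By~(\ref{Eqn:Undo}) there is
one $m$--strand for each $i\in I$, passing through all the vertices
$(i,1,k)$. Along it $k$ changes by $\sigma(i)$ once in every $2r$ steps. We
say that a strand {\em ascends} or {\em descends} according to its sign.

Let $\tilde\ell$ be the $\ell$--strand of $\lambda_*$, let $\tilde m$ be the
$m$--strand of $0$, and put $Y=\tilde\ell\cup\tilde m$. By~(\ref{Eqn:Rare})
these two strands meet at exactly two vertices,
$$o=(\lambda_*,0)\qquad\text{and}\qquad o'=(\lambda_*,P).$$

\begin{define}
We use two choices of signs. In each case we retain only the component of
the cover which contains $Y$.
\begin{itemize}
\item In the cover $N_+$ every strand ascends.
\item In the cover $N_-$ the strand $\tilde\ell$ ascends and all other
$\ell$--strands descend, while $\tilde m$ descends and all other
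$m$--strands ascend.
\end{itemize}
\end{define}

In both covers $\tilde\ell$ has degree $2P$ over $\ell$, the strand
$\tilde m$ has degree $4rP$ over $m$, and $o'$ is halfway around each from
$o$. Thus the two copies of $Y$, and so small neighborhoods of them, are
isomorphic over $B$. We identify these neighborhoods.

\subsection{The fibrations}

We need a standard way of patching functions.

\begin{lemma}
\label{Lem:Patch}
Suppose that $Z$ is a finite disjoint union of points and compact smooth
arcs, and that smooth functions $\theta_0,\theta_1$ agree on $Z$. For any
$\zeta>0$ there is a smooth function, lying between $\theta_0$ and
$\theta_1$, which equals $\theta_1$ near $Z$ and equals $\theta_0$ outside
the $\zeta$--neighborhood of $Z$. Its differential is everywhere within
$\zeta$ of a convex combination of $d\theta_0$ and $d\theta_1$.
\end{lemma}

\begin{proof}
Take $\theta_0+\beta(\theta_1-\theta_0)$, where $\beta$ is a logarithmic
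cutoff. We can make $|d\beta|\cdot\operatorname{dist}(\cdot,Z)$ as small as
we please, while $|\theta_1-\theta_0|$ is at most a constant times
$\operatorname{dist}(\cdot,Z)$.
\end{proof}

For $\theta\in\RR/2P\ZZ$ let $|\theta|\in[0,P]$ denote its distance from
zero.

\begin{lemma}
\label{Lem:Fibration}
For a suitable $n$, independent of $r$, there are fibrations
$\theta_\pm\colon N_\pm\to\RR/2P\ZZ$ and a number $0<\eta<1$ with the
following properties. Write $h_\pm=|\theta_\pm|$.
\begin{enumerate}
\item We have $\|d\theta_\pm\|\le C$. The fibers are connected and have
$|\chi|\le C|\Lambda|$.
\item The restriction of $\theta_\pm$ to each strand is a diffeomorphism.
\item Near $o$ we have $\theta_\pm=x\pm y$. Near $o'$ we have
$\theta_\pm=P+x\pm y$.
\item The functions $h_+$ and $h_-$ agree on $Y$, and also on a neighborhood
of $Z=Y\cap\{\eta/2\le h_+\le P-\eta/2\}$. The sets $Y\cap\{h_+\le\eta\}$
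and $Y\cap\{h_+\ge P-\eta\}$ are small crosses, lying in the coordinate
charts at $o$ and $o'$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the vertices put
$$\tau(i,\nu,k)=k\pm\frac{\nu-r-1}{4r},$$
using the sign of the $m$--strand through the vertex. Then
$|\tau-k|\le1/4$. So $\tau$ increases strictly along ascending strands and
decreases strictly along descending ones, going once around the circle. The
functions $\tau$ for the two covers are equal on $\tilde\ell$ and are
negatives of each other on $\tilde m$.

To extend $\tau$, let $k$ range over $\ZZ$ for the moment, so that $\tau$ is
real valued. Let $\tilde B$ be the universal cover, with basepoint
$\tilde*$. Lift $f$ to $\tilde B$ so that $f(\tilde*)=0$. Our cover is the
set of pairs $(\omega,p)$, with $\omega$ a vertex and $p\in\tilde B$, modulo
$(\omega\gamma,p)\sim(\omega,\gamma p)$ for $\gamma\in\pi_1(B)$. Fix a
smooth compactly supported function $\beta\ge0$ on $\tilde B$, with
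$\beta(\tilde*)=1$, whose translates sum to one. Set
$$\theta(\omega,p)=nf(p)+\sum_{\gamma\in\pi_1(B)}\beta(\gamma^{-1}p)
\bigl(\tau(\omega\gamma)-nf(\gamma\tilde*)\bigr).$$
This is well defined, extends $\tau$, and descends to a map
$N_\pm\to\RR/2P\ZZ$. The generator $t$ changes $k$ by exactly $n$, and the
other generators change it by at most one. Hence
$|\tau(\omega\gamma)-\tau(\omega)-nf(\gamma\tilde*)|$ is bounded in terms of
$\gamma$ alone. Only finitely many $\gamma$ contribute over a compact
fundamental domain. Therefore
\begin{equation}
\label{Eqn:Close}
\|d\theta-n\,df\|\le C,
\end{equation}
with $C$ independent of both $n$ and $r$.

On each strand choose a diffeomorphism to $\RR/2P\ZZ$ which extends $\tau$
and has derivative bounded by $C$. Make the choices for the two covers equal
on $\tilde\ell$ and opposite on $\tilde m$, and let them be given by the
formulas in (3) near $o$ and $o'$. Since $df$ vanishes along strands, the
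difference between these maps and $\theta$ has bounded derivative. It
vanishes at the vertices, where the strands cross transversely. So it
extends to a smooth function on $N_\pm$ with derivative bounded by $C$. Add
this function to $\theta$ and call the result $\theta_\pm$.

Now (2) holds, and (\ref{Eqn:Close}) persists with a larger $C$. Fix $n$ so
large that (\ref{Eqn:Close}) makes $d\theta_\pm$ positive on the suspension
vector field. Then $\theta_\pm$ is a fibration. Its fibers are connected,
because it has degree one on $\tilde\ell$. The tangent bundle of a fiber is
isomorphic to the pullback of $\ker df$. Let $\xi$ be a fixed smooth
$1$--cycle in $B$ dual to the Euler class of $\ker df$, and let $\tilde\xi$
be its full preimage. The covers have degree at most $2P|\Lambda|$, so a
fiber has
$$|\chi|=\frac1{2P}\Bigl|\int_{\tilde\xi}d\theta_\pm\Bigr|\le C|\Lambda|.$$
This proves (1).

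Apply Lemma~\ref{Lem:Patch} at $o$ and $o'$ to obtain (3). The conditions
$\bdy_x\theta_\pm>0$ and $\pm\bdy_y\theta_\pm>0$ are open and convex, so
they are preserved near these points. The values on $Y$ do not change. Thus
$h_+=h_-$ on $Y$. Choose $\eta$ small enough for the last sentence of (4).
Then $Z$ is a union of four arcs.

Consider a strand crossing $Z$ at a vertex. We claim that $h_+$ and $h_-$
increase in the same direction along it. If the vertex lies on $\tilde\ell$,
then $\theta_-=\theta_+$ there. The crossing strand is an $m$--strand other
than $\tilde m$, so it ascends in both covers. If the vertex lies on
$\tilde m$, then $\theta_-=-\theta_+$ there. The crossing strand is an
$\ell$--strand other than $\tilde\ell$, so it ascends in $N_+$ and descends
in $N_-$. In both cases the claim holds.

Thus every convex combination of $dh_+$ and $dh_-$ is nonzero along $Z$, and
also along the crossing strands near $Z$. Use Lemma~\ref{Lem:Patch} to alter
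$h_-$, and with it $\theta_-$, so that $h_-=h_+$ near $Z$. This gives (4).
Neither application of the lemma creates a critical point, on $N_\pm$ or on
a strand. Neither changes the homotopy class of $\theta_\pm$, which
determines the topology of the fiber. So (1) and (2) still hold.
\end{proof}

\section{Gluing four sheets}
\label{Sec:Gluing}

Let $\YY$ be a thin regular neighborhood of $Y$, regarded as a subset of
both $N_+$ and $N_-$. By Lemma~\ref{Lem:Fibration}(4) we may suppose that at
each point of $\YY$ the functions $h_+$ and $h_-$ are equal, or are both
less than $\eta$, or are both greater than $P-\eta$.

Choose $\delta$ so small that $\theta_\pm$ restricts to a diffeomorphism on
every component of the preimage of $L_\delta$, and so that the annuli
$$A=\tilde\ell\times[\delta,3\delta]\qquad\text{and}\qquad
A'=\tilde m\times[2\delta,4\delta]$$
lie in the interior of $\YY$. Their four boundary curves lie over
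$L_\delta$. Counting intersections with $A$ and $A'$ modulo two defines a
$(\ZZ/2\ZZ)^2$--cover $\tilde\YY\to\YY$, branched over $\bdy A\cup\bdy A'$.
Concretely, take four copies of $\YY$, indexed by
$(i,j)\in(\ZZ/2\ZZ)^2$, and cut them along the annuli. Reglue so that
crossing $A$ changes $i$ and crossing $A'$ changes $j$. The boundary of
$\tilde\YY$ consists of four copies of $\bdy\YY$.

\begin{define}
Let $N_{00}$, $N_{10}$ and $N_{01}$ be copies of $N_+$, and let $N_{11}$ be
a copy of $N_-$. Remove the interior of $\YY$ from each of these {\em
sheets}, and attach what remains to the corresponding boundary component of
$\tilde\YY$. Call the resulting closed connected manifold $X$.
\end{define}

The maps to $B$ fit together to give a branched covering $X\to B$ of degree
at most $8P|\Lambda|$. Let $K\subset X$ be the preimage of $L_\delta$. The
local degree is one off $K$ and is one or two along $K$. Since $q$ is even,
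the homeomorphism $(B,L)\to(B,L_\delta)$ makes $X$ the underlying space of
an orbifold cover $\OO_r\to\OO$.

The inequalities $h_\pm\le\eta$, $\ \eta\le h_\pm\le P-\eta$ and
$h_\pm\ge P-\eta$ cut each sheet into three parts, and they all cut $\YY$ in
the same way. So they give a decomposition
$$X=X^-\cup X^0\cup X^+,$$
and the functions $h_\pm$ combine to give $h\colon X^0\to[\eta,P-\eta]$.

\begin{lemma}
\label{Lem:Middle}
The pair $(X^0,K\cap X^0)$ is the product of an interval and a closed
surface with marked points. The absolute value of the Euler characteristic
of this surface, and the number of marked points, are at most $C|\Lambda|$.
\end{lemma}

\begin{proof}
On the middle part of $N_\pm$ choose a vector field which is tangent to the
preimage of $L_\delta$ and on which $dh_\pm$ equals one. These conditions
are convex, so we may use the same field in both covers near $A\cup A'$. The
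flows lift to $X^0$ and give the product structure.

A level set of $h$ is made of eight fibers, two from each sheet, cut and
reglued along a bounded number of arcs. Each cover has at most $2|\Lambda|$
strands. So each fiber meets the preimage of $L_\delta$ in at most
$4|\Lambda|$ points. Now apply Lemma~\ref{Lem:Fibration}(1).
\end{proof}

\section{The two ends}
\label{Sec:Ends}

Before the gluing, the bottom part of each sheet is a product neighborhood
of a closed fiber. We show that the gluing destroys these closed surfaces.

\begin{lemma}
\label{Lem:Ends}
Each of $X^-\smallsetminus K$ and $X^+\smallsetminus K$ is homotopy
equivalent to a graph in which the meridians of the arcs of $K$ are
represented by distinct one-edge loops.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Fibration}(3) the two cases are alike, so consider $X^-$.
Let $Q=\YY\cap\{h_+\le\eta\}$. This is a ball, a regular neighborhood of the
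cross at $o$. Its frontier in $\{h_\pm\le\eta\}$ is a four-holed sphere. The
preimage of $L_\delta$ meets $Q$ in four straight rods. In order of height,
these are parallel to the $x$--, $y$--, $x$-- and $y$--axes. Let
$\tilde Q\subset\tilde\YY$ be the preimage of $Q$.

The fiber $\theta_\pm^{-1}(0)$ meets $Q$ in a disk, lying in the plane
$x\pm y=0$. Let $e_\pm$ be the boundary of this disk, and let $\Phi_\pm$ be
the rest of the fiber. The set $\{h_\pm\le\eta\}$ is a product neighborhood
of the fiber. In each half of it the cross consists of two monotone arcs
issuing from $o$. All arcs of the link other than the four rods cross the
product monotonically and miss $Q$. So $\{h_\pm\le\eta\}$ is a regular
neighborhood of $Q\cup\Phi_\pm$, compatibly with the link. It follows that
$X^-\smallsetminus K$ is homotopy equivalent to $\tilde Q\smallsetminus K$
with four punctured surfaces attached along their outer boundaries. Three
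are copies of $\Phi_+$, attached along the lifts of $e_+$ in the sheets
$00$, $10$ and $01$. The fourth is a copy of $\Phi_-$, attached along the
lift of $e_-$ in the sheet $11$.

We next compute $e_\pm$. A path rising through $Q$ passes each rod on one
side or the other. Thus the complement of the rods is homotopy equivalent to
a chain of four circles. Collapse the path rising through the quadrant
$\{x>0,\ y<0\}$. This leaves a rose whose petals
$\alpha_1,\beta_2,\alpha_3,\beta_4$ are meridians of the rods. A rising path
reads $\alpha_i$ if it passes the $i$th rod on the side $y>0$, and it reads
$\beta_i$ if it passes the $i$th rod on the side $x<0$. Each of $e_\pm$
rises through one quadrant and returns through the opposite one. Hence
$$e_+=\alpha_1\beta_2\alpha_3\beta_4
\qquad\text{and}\qquad
e_-=\alpha_1\alpha_3\beta_4^{-1}\beta_2^{-1}.$$

The space $\tilde Q\smallsetminus K$ is homotopy equivalent to the four-fold
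cover of the rose with vertices $(i,j)$, in which the $\alpha$'s change $i$
and the $\beta$'s change $j$. This graph is a union of eight circles, each
with two edges. Write $\alpha_1^j,\alpha_3^j$ for the circles through
$(0,j)$ and $(1,j)$, and $\beta_2^i,\beta_4^i$ for those through $(i,0)$ and
$(i,1)$. They are the meridians of the eight arcs of $K\cap\tilde Q$. In
each circle slide one edge along the other. The circle becomes a one-edge
loop, which represents the meridian, together with a {\em connecting edge}.
Give the connecting edge the name of its circle.

Each attaching curve runs once over each of four connecting edges, and
otherwise only over meridian loops. From the words for $e_\pm$ we find these
edges to be as follows.
$$\begin{array}{c|c|cccc}
\text{sheet}&\text{curve}&\multicolumn{4}{c}{\text{connecting edges}}\\
\hline
00&e_+&\alpha_1^0&\beta_2^1&\alpha_3^1&\beta_4^0\\
10&e_+&\alpha_1^0&\beta_2^0&\alpha_3^1&\beta_4^1\\
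01&e_+&\alpha_1^1&\beta_2^1&\alpha_3^0&\beta_4^0\\
11&e_-&\alpha_1^1&\beta_2^1&\alpha_3^1&\beta_4^1
\end{array}$$

Up to homotopy, attaching a connected punctured surface along its outer
boundary amounts to adding a rose and one $2$--cell. The rose has two petals
for each handle, and one meridian petal for each puncture. The boundary of
the $2$--cell runs once along the attaching curve and otherwise stays in the
new rose. So we have a complex with exactly four $2$--cells, one for each
row of the table.

The edge $\beta_2^0$ occurs only in row $10$, and $\alpha_3^0$ occurs only
in row $01$. Collapse these two cells from these free edges. Now
$\alpha_1^0$ occurs only in row $00$, and $\alpha_1^1$ occurs only in row
$11$. Collapse these cells as well. What remains is a graph, and it still
contains every meridian loop.
\end{proof}

\begin{corollary}
\label{Cor:Handlebody}
In any finite manifold cover of $\OO_r$, every component of the preimage of
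$X^-$ or $X^+$ is a handlebody.
\end{corollary}

\begin{proof}
Up to homotopy, such a component is obtained from a finite cover of the
graph of Lemma~\ref{Lem:Ends} by attaching a disk along each circle lying
over a meridian loop. These circles are embedded and have no edges in
common. So the component is homotopy equivalent to a graph. It is compact
and orientable, and it contains no fake balls because it lies in a
hyperbolic manifold. Hence it is irreducible with free fundamental group,
and so is a handlebody.
\end{proof}

\begin{remark}
If all four sheets were copies of $N_+$, the last row of the table would be
$\alpha_1^1,\beta_2^0,\alpha_3^0,\beta_4^1$. Every edge would then occur
twice, and $X^-$ would contain a closed nonseparating surface. This is why
$\tilde m$ is reversed in one sheet. The price is that $\tilde\ell$ and
$\tilde m$ must not meet at intermediate heights, since the two copies of
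$Y$ would no longer match. Property~(\ref{Eqn:Rare}) keeps them apart for
$P$ steps using fibers of size only $\log^2P$.
\end{remark}

\section{Proof of the main theorem}
\label{Sec:Proof}

Let $M_r$ be the cover of $\OO$ corresponding to
$\pi_1(M)\cap\pi_1(\OO_r)$. It covers $M$, with degree
\begin{equation}
\label{Eqn:Degree}
D_r\le8P|\Lambda|\le CP\log^2P.
\end{equation}
It also covers $\OO_r$, with degree at most that of $M\to\OO$. Let $V$, $R$
and $W$ be the preimages in $M_r$ of $X^-$, $X^0$ and $X^+$.

By Lemma~\ref{Lem:Middle} the set $R$ is a product $S\times[0,1]$. By
Corollary~\ref{Cor:Handlebody} every component of $V$ or $W$ is a
handlebody, and so has connected boundary. Since $M_r$ is connected, each of
$V$, $R$ and $W$ is connected. Thus $M_r=V\cup R\cup W$ is a Heegaard
splitting. Lemma~\ref{Lem:Middle}, the Riemann--Hurwitz formula
and~(\ref{Eqn:Size}) bound its genus:
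$$g_r\le C|\Lambda|\le C\log^2P.$$

Pull $h$ back to $R$. The map $M\to B$ is Lipschitz, and so, uniformly in
$\delta$, is the homeomorphism $(B,L)\to(B,L_\delta)$. By
Lemma~\ref{Lem:Fibration}(1) the change in $h$ along a path in $R$ is
therefore at most $C$ times the hyperbolic length of the path. So the
splitting has width at least $(P-2\eta)/C$.

The diameter of $M_r$ is at most $CD_r$, so it follows that $P\le CD_r$. In
particular $D_r\to\infty$ and, by~(\ref{Eqn:Degree}), the quantities
$\log P$ and $\log D_r$ are comparable. This gives $g_r\le C\log^2D_r$.

Finally, the injectivity radius of $M_r$ is at least that of $M$. For large
$r$, Theorem~\ref{Thm:Width} and~(\ref{Eqn:Degree}) give
$$d_r\ \ge\ \frac{P}{Cg_r}\ \ge\ \frac{P}{C\log^2P}\ \ge\
\frac{D_r}{C\log^4D_r}.$$
Discarding finitely many $r$ completes the proof of Theorem~\ref{Thm:Main}.
\qed

\begin{thebibliography}{99}

\bibitem{BCW} D~Bachman, D~Cooper, M\,E~White, \emph{Large embedded balls
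and Heegaard genus in negative curvature}, Algebr. Geom. Topol. 4 (2004)
31--47

\bibitem{Bennett} C\,H~Bennett, \emph{Logical reversibility of computation},
IBM J. Res. Develop. 17 (1973) 525--532

\bibitem{BS} I~Biringer, J~Souto, \emph{A finiteness theorem for hyperbolic
3--manifolds}, J. London Math. Soc. 84 (2011) 227--242

\bibitem{Canary} R\,D~Canary, \emph{A covering theorem for hyperbolic
3--manifolds and its applications}, Topology 35 (1996) 751--778

\bibitem{DM} W\,D~Dunbar, G\,R~Meyerhoff, \emph{Volumes of hyperbolic
3--orbifolds}, Indiana Univ. Math. J. 43 (1994) 611--637

\bibitem{FL} A~Fathi, F~Laudenbach, \emph{Diff\'eomorphismes pseudo-Anosov
et d\'ecomposition de Heegaard}, C. R. Acad. Sci. Paris S\'er. A-B 291
(1980) A423--A425

\bibitem{Hartshorn} K~Hartshorn, \emph{Heegaard splittings of Haken
manifolds have bounded distance}, Pacific J. Math. 204 (2002) 61--75

\bibitem{HTT} J~Hass, A~Thompson, W~Thurston, \emph{Stabilization of
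Heegaard splittings}, Geom. Topol. 13 (2009) 2029--2050

\bibitem{Hatcher} A~Hatcher, \emph{On triangulations of surfaces}, Topology
Appl. 40 (1991) 189--194

\bibitem{Hempel} J~Hempel, \emph{3--manifolds as viewed from the curve
complex}, Topology 40 (2001) 631--657

\bibitem{Lackenby} M~Lackenby, \emph{Heegaard splittings, the virtually
Haken conjecture and Property $(\tau)$}, Invent. Math. 164 (2006) 317--359

\bibitem{Maher} J~Maher, \emph{Heegaard gradient and virtual fibers}, Geom.
Topol. 9 (2005) 2227--2259

\bibitem{MM} H\,A~Masur, Y\,N~Minsky, \emph{Geometry of the complex of
curves I: Hyperbolicity}, Invent. Math. 138 (1999) 103--149

\bibitem{ST} M~Scharlemann, M~Tomova, \emph{Alternate Heegaard genus bounds
distance}, Geom. Topol. 10 (2006) 593--617

\bibitem{Schleimer} S~Schleimer, \emph{The disjoint curve property}, Geom.
Topol. 8 (2004) 77--113

\bibitem{SM} L\,J~Stockmeyer, A\,R~Meyer, \emph{Word problems requiring
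exponential time}, from: ``Fifth Annual ACM Symposium on Theory of
Computing'' (1973) 1--9

\bibitem{Thurston82} W\,P~Thurston, \emph{Three-dimensional manifolds,
Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982)
357--381

\bibitem{Thurston88} W\,P~Thurston, \emph{On the geometry and dynamics of
diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988) 417--431

\end{thebibliography}

\end{document}
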